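\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{The growth rate inequality fails for smooth self-maps of the four-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

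\begin{abstract}
Let $m\ge 4$ and $|d|\ge 2$. There is a $C^\infty$ self-map $f$ of $S^m$ of degree $d$ such that $f^n$ has at most $9n^4$ fixed points for every $n\ge1$. Thus Shub's growth rate inequality, which is true on $S^2$, is false for smooth maps on every sphere of dimension at least four.
\end{abstract}

\maketitle

\section{Introduction}

Shub and Sullivan \cite{SS} proved that a $C^1$ self-map of a closed manifold has infinitely many periodic points as soon as the Lefschetz numbers $L(f^n)$ are unbounded. They asked whether, for a smooth map, $\#\Fix(f^n)$ must grow at least at the exponential rate of $|L(f^n)|$. Shub returned to the problem in \cite{Shub78} and \cite{Shub06}. On $S^m$ we have $L(f^n)=1+(-1)^m\deg(f)^n$, so the problem is to decide the \emph{growth rate inequality}
\begin{equation}\label{eq:gri}
\limsup_{n\to\infty}\frac1n\log\#\Fix(f^n)\ \ge\ \log|\deg(f)|.
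\end{equation}

The inequality was first verified for special classes, such as rational maps \cite{Shub78}, surface maps that preserve a singular foliation \cite{PS,HMS} and certain maps with two attracting fixed points \cite{Hon}; see the survey \cite{X}. Myszkowski \cite{My} has recently proved it for all $C^1$ maps of $S^2$. For $m>2$, lower bounds are known in the presence of an invariant foliation \cite{GMN1,GMN2} and, by work of Barge and Hern\'andez-Corbato \cite{BH}, of a completely invariant sphere of codimension two. In the opposite direction, Graff and Jezierski \cite{GJ} showed that on a simply connected manifold of dimension at least three every homotopy class contains a $C^1$ map with few periodic points up to a prescribed period. Their map depends on the period, so it does not decide \eqref{eq:gri}.

We prove that from dimension four on the inequality is false, even for $C^\infty$ maps, and that the degree forces no exponential growth at all.

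\begin{theorem}\label{thm:main}
For all integers $m\ge4$ and $|d|\ge2$ there is a $C^\infty$ map $f\colon S^m\to S^m$ of degree $d$ such that
\[
\#\Fix(f^n)\le 9n^4\qquad\text{for every } n\ge1 .
\]
\end{theorem}

Some fixed points of $f^n$ necessarily have exponentially large index. The entropy of $f$ is at least $\log|d|$ by \cite{MP}, although $f$ has no horseshoe.

The theorem also shows that the bound of Barge and Hern\'andez-Corbato is optimal for $m\ge6$. Let $P=S^m\cap\{x_0=x_1=0\}$. They prove that if $f$ is $C^1$, $\deg(f)\neq0$ and $f^{-1}(P)=P$, then the growth rate of $\#\Fix(f^n)$ is at least $\log|\deg(f)/\deg(f_{|P})|$.

\begin{corollary}
Let $m\ge6$ and $|d|,|e|\ge2$. There is a $C^\infty$ map $f\colon S^m\to S^m$ with $f^{-1}(P)=P$, $\deg(f_{|P})=d$, $\deg(f)=de$ and $\lim\frac1n\log\#\Fix(f^n)=\log|e|$.
\end{corollary}

Indeed, take $g\colon P\to P$ from Theorem \ref{thm:main} and put $f(\omega\sin t,\,p\cos t)=(\omega^e\sin a(t),\,g(p)\cos a(t))$ for $\omega\in S^1$ and $p\in P$. Here $a$ is a smooth self-map of $[0,\pi/2]$ that vanishes only at $0$, is flat there, equals $\pi/2$ near $\pi/2$ and has one interior fixed point. Then $\#\Fix(f^n)=\#\Fix(g^n)+|e^n-1|(1+\#\Fix(g^n))$.

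The proof of Theorem \ref{thm:main} starts from a horseshoe multiplied by the identity of a plane. If we compose a map with the gradient flow of a function that does not decrease along orbits, the periodic orbits that survive are made of critical points. So the task is to move critical points. We push them along a tree of invariant sets. On the way, periodic orbits are split off and carried to a few common destinations, where they are fused. The infinite branches of the tree accumulate on a set without periodic points. The result is smooth because the whole tree runs through finitely many fixed pieces, and the infinitely many other modifications can be made arbitrarily small. Two dimensions are used to braid horseshoes and two to carry large indices. The method therefore leaves open the case of smooth maps of $S^3$, and it says nothing about real-analytic maps.

Several ingredients are borrowed. Periodic orbits are split off by a variant of Lazard elimination \cite{Re}. The finite set of moves in Lemma \ref{lem:chain} uses the commutator method of Barrington and of Ben-Or and Cleve \cite{Ba,BC}, together with Bennett's way of erasing an input \cite{Be}; Salo \cite{Sa} applies such methods to cellular automata. We also use Klee's trick for joining two embeddings \cite{Kl}, period doubling as a way to remove sinks (cf.\ \cite{BF}), Conley's Lyapunov functions \cite{Co}, and the fusion of critical points along an arc (cf.\ \cite{Ta}).

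In Section \ref{sec:setting} we reduce Theorem \ref{thm:main} to Theorem \ref{thm:lyap}, a statement about Lyapunov functions. Section \ref{sec:symb} contains the combinatorics and Section \ref{sec:tree} realizes it in $\R^3$. The last section proves Theorem \ref{thm:lyap}.

\section{Setting}\label{sec:setting}

Smooth means $C^\infty$, and $d$ is fixed. Points of $\R^4$ are written $(z,v)$ with $z=(x,y,u)$. A function is \emph{regular} at a point if it is smooth near that point and its differential there is not zero.

We first fix a function $V_0$ on the $(u,v)$-plane with a single saddle. Let $(r,\theta)$ be polar coordinates, and consider two functions that are positively homogeneous of degree one.
\begin{itemize}
\item $V^{\rm in}=r\Phi_0(\theta)$, where $\Phi_0\le\sin$ is smooth, equals $\sin$ outside a compact subset of $(\pi/2,\pi)$, and has exactly two zeros in that interval, both simple.
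\item $V^{\rm out}=r\Phi_1(\theta)$ equals $v$ for $v\ge0$ and $v\,\omega(u/v)$ for $v<0$. Here $\omega$ is smooth, even and nondecreasing on $[0,\infty)$, equals $-1$ near $0$ and $1$ on $[1/3,\infty)$, and has a simple positive zero.
\end{itemize}
Note that $u\,\partial_uV^{\rm out}\le0$ and that $V^{\rm out}=v$ for $v\ge-3|u|$. Both $\Phi_0$ and $\Phi_1$ have four zeros, all simple, and equal $\sin$ near $\theta=0$. Join them by a smooth path $\Phi_s$ of such functions, first moving the zeros and then interpolating linearly. Put $V_0=r\Phi_{s(\log r)}(\theta)$, where $s$ passes from $0$ to $1$ so slowly that $|\nabla V_0|$ is bounded below by a positive constant off the origin. We arrange that $V_0=V^{\rm in}$ near the origin and $V_0=V^{\rm out}$ for $r\ge1/2$. On a sector around the positive $u$-axis, $V_0=v$. We regard $V_0$ as a function on $\R^4$, and we put
\[
\Omega=\{u\ge-3\}\cap\big(\{u\le1\}\cup\{v\ge-2\}\big)\subset\R^4 .
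\]

\begin{theorem}\label{thm:lyap}
There are a cube $B=[-b,b]^3$ with $b>3$, an open set $U\subset\R^3$, smooth maps $G\colon U\to\R^3$ and $\beta\colon U\to[0,\infty)$, and a possibly discontinuous function $V\colon\R^4\to\R$ with the following properties, where $F_0(z,v)=(G(z),v+\beta(z))$.
\begin{itemize}
\item[(i)] $U\cap\{u<2\}=J\times\R\times(-\infty,2)$, and $G(z)=(\phi(x),0,u)$ on this set. Here $J\subset(-1,1)$ is a union of $|d|$ disjoint open intervals, each mapped diffeomorphically onto $\R$ by $\phi$, and $\phi'$ has the sign of $d$. The rest of $U$ and its image lie in $B\cap\{u\ge2\}$.
\item[(ii)] $\beta=0$ for $u\le1$, and $\beta\to\infty$ at every point of $\partial U\cap\{u\ge2\}$.
\item[(iii)] $V=V_0$ where $u\le-2$ or $|v|\ge1$. Moreover $V\circ F_0\ge V$ at every $(z,v)\in\Omega$ such that $z\in U\cap2B$ and $G(z)\in2B$.
\item[(iv)] The closed set $S$ of points at which $V$ is not regular contains at most $8n^4$ fixed points of $F_0^n$, for every $n\geq 1$.
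\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Multiply $\nabla V$ on $\R^4-S$ by a positive function that decays so fast that the product extends by zero to a smooth vector field of norm at most $1$. Its time-one map $\varphi$ fixes $S$ pointwise, and $V\circ\varphi>V$ off $S$.

Choose a smooth map $\mathfrak r\colon\R^4\to\Omega$ that changes only $u$ and is the identity on $\{u\ge-2,\,v\ge-1\}$, a set that contains $S$. We require it to move $u$ towards $0$, within the region $\{u\le-2\}$ or within $\{u\ge0,\,v\le-1\}$. Then $V\circ\mathfrak r\ge V$, because $V=V^{\rm out}$ in both regions. Put $F_1=\varphi\circ F_0\circ\mathfrak r$ on the open set $\mathfrak r^{-1}(U\times\R)$, and let $F_1$ double $m-4$ further coordinates $x'$. Write
\[
p=(x,v,x')\in\R^{m-2}\subset S^{m-2},\qquad \zeta=(y,u)\in\R^2=\C .
\]
The $\zeta$-component of $F_1$ lies in $E=[-b-1,b+1]^2$. By (i) and (ii), the $p$-component tends to $\infty$ at every boundary point of the domain in $S^{m-2}\times\C$. For $v\to-\infty$ this holds because $\beta\circ\mathfrak r=0$ when $v\le-2$.

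Take $b'>2b$ such that $V_0=|v|$ for $|u|\le b+1$ and $|v|\ge b'$. Let $k_1,k_2\colon\R^{m-2}\to[0,1]$ be smooth and compactly supported, with $k_1=1$ on $[-b',b']^{m-2}$ and $k_2=1$ on $\supp k_1$. Put $\pi(p,\zeta)=(p/k_1(p),k_2(p)\zeta)$. Then $F=\pi\circ F_1$, extended by the constant $(\infty,0)$, is a smooth map $S^{m-2}\times\C\to S^{m-2}\times E$.

Consider a periodic orbit of $F$ other than $(\infty,0)$. Along it $x'=0$, $|x|\le b$ and $\zeta\in E$. Since $\pi$ does not decrease $|x|$ and $\varphi$ moves points by at most $1$, the inequality in (iii) applies at each step. Also, at each step $\pi$ either does nothing or strictly increases $V=|v|$. So none of $\mathfrak r,F_0,\varphi,\pi$ decreases $V$ along the orbit, and by periodicity none increases it. Hence the orbit lies in $S$ and is an orbit of $F_0$. By (iv), $\#\Fix(F^n)\le 8n^4+1$.

Write $F(p,0)=(f_1(p),f_2(p))$. Shrinking the time of the flow to zero, we see that $f_1$ has the degree of the proper map $(\phi(x),v,2x')$, namely $d$. Identify $S^{m-2}\times\C$ with the complement of a great circle in $S^m\subset\C\times\R^{m-1}$ by $(p,\zeta)\mapsto(\zeta,p)/\sqrt{1+|\zeta|^2}$, where $S^{m-2}$ is now the unit sphere. Take $a$ with $E\subset\{|\zeta|<a\}$ and a smooth nonincreasing function $k$, equal to $1$ near $(-\infty,0]$ and to $0$ near $[1,\infty)$. Define
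\[
f(p,\zeta)=\begin{cases}
F\big(p,\,k(|\zeta|-a)\zeta\big) & |\zeta|\le a+1,\\
\big(f_1(p),\,k(|\zeta|-a-1)f_2(p)\big) & a+1\le|\zeta|\le a+2,\\
\big(f_1(p),\,e^{i}\frac{\zeta}{|\zeta|}\cot(\frac\pi2k(|\zeta|-a-2))\big) & |\zeta|\ge a+2.
\end{cases}
\]
An infinite cotangent stands for the point $e^i\zeta/|\zeta|$ of the great circle. This extends to a smooth self-map of $S^m$, of degree $\deg(f_1)=d$. An orbit that never enters $S^{m-2}\times E$ is not periodic, since $\arg\zeta$ advances along it by one radian at each step. So $f$ and $F$ have the same periodic points.
\end{proof}

\section{Symbolic dynamics}\label{sec:symb}

All shifts are one-sided, $\sigma$ is the shift map, and subshifts satisfy $\sigma(\Sigma)=\Sigma$. We abbreviate subshift of finite type by SFT. The factors of a product alphabet are called \emph{tracks}. A shift-commuting map $\Psi$ has \emph{window} $r$ if $\Psi(\xi)_0$ depends only on $\xi_0,\dots,\xi_{r-1}$.

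\subsection{Splitting off periodic orbits}

Consider letters made of a \emph{digit} in $\{1,\dots,|d|\}$ and a \emph{tag} in $\{*,0,1\}$. A \emph{block} is a word whose last tag, and no other, is a star. Let $\cC_0$ consist of the $|d|$ blocks of length one. Given $\cC_k$, choose $a_k\in\cC_k$ of minimal length $\ell_k$, and put
\[
\cC_{k+1}=(\cC_k-\{a_k\})\cup\{\bar w a_k: w\in\cC_k\}.
\]
Here $\bar w$ is $w$ with its star replaced by $\omega_k$, the parity of the exponent of $2$ in $\ell_k$.

By induction, the digit string of a block of $\cC_k$ is never a suffix of that of another. Clearly $\ell_k\le\ell_{k+1}\le2\ell_k$. New blocks are longer than $a_k$, so the $a_k$ have distinct digit strings. Thus at most $|d|^\ell$ indices have $\ell_k=\ell$. In particular $\ell_k\to\infty$, and every block of $\cC_k$ is eventually chosen.

We decorate the concatenations of blocks of $\cC_k$ with three more tracks. Let $D_n$ be the string of digits from position $n$ to the end of its block.
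\begin{itemize}
\item The \emph{address} track shows the digits of $a_k$ in the last $\ell_k$ positions of every block and is blank elsewhere.
\item The \emph{instruction} at $n$ is \emph{flip} if $D_n$ is the digit string of $a_k$, \emph{keep} if it is a proper suffix of that string, and \emph{reset} otherwise.
\item The \emph{state} track, whose possible values are $1$, $-1$ and blank, is blank.
\end{itemize}
The resulting alphabet $\cB$ does not depend on $k$. The tails of decorated concatenations form an SFT $\Sigma_k\subset\cB^\N$, and $\Sigma_0$ is a full shift on $|d|$ letters. Let $p_k\subset\Sigma_k$ be the orbit of $a_ka_k\cdots$, which has $\ell_k$ points. A sequence of $\Sigma_k$ without resets enters $p_k$ within $\ell_k$ steps.

Let $\hat\Sigma_k$ be the SFT obtained from $\Sigma_k$ by filling the state track with signs $s_n$, in all possible ways, subject to
\begin{equation}\label{eq:rule}
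s_n=1 \text{ at a reset},\qquad s_n=s_{n+1}\text{ at a keep},\qquad s_n=-s_{n+1}\text{ at a flip}.
\end{equation}

\begin{lemma}\label{lem:codes}
\begin{itemize}
\item[(i)] The subshifts $\Sigma_k,\hat\Sigma_k$, $k\ge0$, are pairwise disjoint.
\item[(ii)] There is a conjugacy $\hat\Sigma_k\to\Sigma_{k+1}$ which, together with its inverse, has window $3\ell_k$.
\item[(iii)] No periodic sequence is a limit of points of $\Sigma_k\cup\hat\Sigma_k$ along a sequence $k\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) They are distinguished by the address and state tracks.

(ii) Replace a star at $n$ by $\omega_k$ when $s_{n+1}=-1$, and redecorate. By \eqref{eq:rule}, the star preceding a block is erased exactly when that block is $a_k$ and its own star is retained. So the result is made of blocks of $\cC_{k+1}$, and every point of $\Sigma_{k+1}$ arises in this way. The window is at most $\ell_{k+1}+1$. By the suffix property, a star was erased at $n$ exactly when the next $\ell_k$ digits and tags of the image spell $a_k$. This recovers the old tags, and then the old addresses and instructions. The state is $1$ at a reset. Elsewhere it is determined by whether the next old star, which is less than $\ell_k$ positions ahead, was erased.

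(iii) Suppose that such a limit has period $q$, and extend its digits and tags periodically to $\Z$. A diagonal argument gives sets $\Z=Z_0\supset Z_1\supset\cdots$ with these properties: $Z_k$ is the set of block ends of a decomposition of the digits into strings from $\cC_k$; $Z_{k+1}$ comes from $Z_k$ by the erasing rule in (ii); and the tag is $\omega_k$ on $Z_k-Z_{k+1}$.

If $Z_k$ is $q$-periodic and some block differs from $a_k$, the rule determines $Z_{k+1}$, which is then $q$-periodic. Since $\ell_k\to\infty$, there is a $k$ for which all blocks equal $a_k$. From then on all blocks are equal, and their length doubles each time that block is chosen. Hence there are integers $n_t$, $t\ge0$, with $n_{t+1}-n_t\in2^t\ell_k\Z$, such that the tag is constant on $n_t+2^{t+1}\ell_k\Z$ and the constants alternate between $0$ and $1$. For large $t$, $\gcd(2^t\ell_k,q)$ does not depend on $t$, so $n_{t+1}\in n_t+2^{t+1}\ell_k\Z+q\Z$. This contradicts the periodicity of the tags.
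\end{proof}

\subsection{A finite set of moves}

We need to perform all these conjugacies with finitely many automorphisms, and without visiting any sequence twice.

\begin{lemma}\label{lem:chain}
There are a finite alphabet $\cA=\cB\times\cB'$, a letter $0\in\cB'$ and a finite set $\cG$ of automorphisms of $\cA^\N$ with the following property. Let $\Sigma,\Sigma'\subset\cB^\N$ be disjoint SFTs in which stars recur at bounded distances, all at least $\ell$. Let $\Psi\colon\Sigma\to\Sigma'$ be a conjugacy such that $\Psi^{\pm1}$ have window $3\ell$. Then there are $g_1,\dots,g_N\in\cG$ such that
\[
g_N\cdots g_1(\xi,0)=(\Psi(\xi),0)\qquad\text{for all }\xi\in\Sigma,
\]
and the SFTs $g_i\cdots g_1(\Sigma\times\{0\})$, $0\le i\le N$, are pairwise disjoint and project onto $\Sigma$ or $\Sigma'$.
\end{lemma}

\begin{proof}
Make $\cB$ an abelian group. We begin with tracks $\xi,\xi'$ over $\cB$ and $t_1,t_2,t_3$ over $\Z/2$. If $\Pi$ is an additive operator on binary sequences that depends on $\xi$, let $E_{ij}(\Pi)$ be the involution that adds $\Pi t_j$ to $t_i$. For distinct $i,j,k$,
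\[
\big(E_{ij}(\Pi)E_{jk}(\Pi')\big)^2=E_{ik}(\Pi\Pi').
\]
For $a\in\cB$, let $(\Pi_at)_n$ be $t_{n+1}$ if $\xi_n=a$ and $0$ otherwise. The \emph{basic} automorphisms are the $E_{ij}(\Pi_a)$, the addition of the constant sequence $1$ to $t_3$, and the addition of a given letter to $\xi'_n$ wherever $(t_1)_n=1$. None changes $\xi$.

For a word $w$ of length $r$ put $\Pi_w=\Pi_{w_0}\cdots\Pi_{w_{r-1}}$. Then $\Pi_w1$ marks the occurrences of $w$ in $\xi$, and $E_{13}(\Pi_w)$ is a product of at most $4^r$ basic automorphisms. Starting with $t_1=t_2=t_3=0$, we add $1$ to $t_3$, apply $E_{13}(\Pi_w)$, add a letter to $\xi'$ at the marked places, and undo the first two steps. Doing this for every word of length $3\ell$, we add to $\xi'$ any prescribed function of $\xi$ of window $3\ell$. It takes at most $K^\ell$ steps, where $K=5(4\#\cB)^3$. So $\Psi$ is realized by two such computations and a swap:
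\[
(\xi,0)\longmapsto(\xi,\Psi\xi)\longmapsto(\Psi\xi,\xi)\longmapsto(\Psi\xi,0).
\]

To separate the intermediate subshifts we add a counter. It has two tracks $\gamma,\gamma'$ over $\Z/K$ and a track $\nu$ over $\Z/(K+2)$, which will always be constant. Let $\mathbf m$ be the indicator sequence of the stars of the first track. For $\alpha\in\Z/K$ consider the automorphism
\begin{equation}\label{eq:push}
(\gamma,\gamma')\longmapsto((\sigma+\alpha)\gamma+\gamma',\,\gamma).
\end{equation}
Applied along a word $\alpha_1\cdots\alpha_i$ with $i<\ell$, these take $(\mathbf m,0)$ to $(q_i(\sigma)\mathbf m,q_{i-1}(\sigma)\mathbf m)$, where $q_{-1}=0$, $q_0=1$ and $q_i=(\sigma+\alpha_i)q_{i-1}+q_{i-2}$. Both polynomials can be read in any $\ell$ consecutive positions that end at a star. Since $q_i$ is monic of degree $i$, division with remainder then recovers the word.

Traverse the tree of words of length less than $\ell$ in depth-first order. At each vertex let $\nu$ take the values $1,\dots,K+1$ in turn, advancing after each child has been explored or, at a leaf, without moving. This walk begins and ends at the empty word, has at least $K^\ell$ steps and never repeats a pair (word, $\nu$). Each step applies a map \eqref{eq:push}, its inverse or the identity, and adds a constant to $\nu$.

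The first move adds $\mathbf m$ to $\gamma$ and $1$ to $\nu$. We then run the walk simultaneously with the first computation, padded with identities. A single move subtracts $\mathbf m$ from $\gamma$, swaps $\xi$ and $\xi'$, adds the new $\mathbf m$ to $\gamma$ and returns $\nu$ to $1$. We run the walk again with the second computation, and a last move clears $\gamma$ and $\nu$. All moves come from a finite list that is independent of $\ell$. The first track and the counter distinguish all the stages.
\end{proof}

We identify $\cB$ with $\cB\times\{0\}$ and call a sequence of SFTs as in the lemma a \emph{chain}. Fix a chain from $\hat\Sigma_k$ to $\Sigma_{k+1}$ for each $k$. Let $k^*$ be the least index with $\ell_{k^*}=\ell_k$. Fix also a chain from $p_k$ to $p_{k^*}$ for the conjugacy that preserves the positions of the stars. If $k=k^*$, this chain has no moves.

\section{A tree of invariant sets}\label{sec:tree}

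\subsection{Routes}

A \emph{complete orbit} of $G$ is a sequence $(z_n)_{n\in\Z}$ with $G(z_n)=z_{n+1}$. We write $\Inv X$ for the union of the complete orbits contained in $X$.

\begin{definition}
A \emph{route} is a compact set $R=G(R)$ together with smooth functions $\tau=\tau_R$ and $\varrho=\varrho_R$ defined near it. We require that $\tau\circ G=\tau$ and $d\tau\ne0$ near $R$, that $0\le\tau\le1$ and $\varrho=0$ on $R$, and that $\varrho$ vanish near the two \emph{ends} $R^0=R\cap\{\tau=0\}$ and $R^1=R\cap\{\tau=1\}$.

A point $z$ is \emph{lateral} if $\varrho(z)\ne0$, $d\varrho\wedge d\tau\ne0$ at $z$, and $|\varrho\circ G|\ge|\varrho|$ near $z$.
\end{definition}

One should think of a route as a family of isolated invariant sets with parameter $\tau$. Isolation will fail only at junctions, where the extra orbits are lateral.

\begin{proposition}\label{prop:tree}
There are $U$ and $G$ as in Theorem \ref{thm:lyap}(i), a compact set $Y\subset U$ with $G(Y)\subset Y$, and a rooted tree of routes. Each route either has two children or is \emph{terminal}. Group the terminal routes with the same final end into a \emph{cluster}, and let every other route be a cluster by itself. The following hold.
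\begin{itemize}
\item[(N1)] Let $\Lambda$ be the maximal invariant set of $\phi$. The part of the root in $\{u<2\}$ is $\Lambda\times\{0\}\times[0,2)$. Near it $\varrho=0$ and $\tau$ is a function of $u$, equal to $u$ near $0$. The other routes and $Y$ lie in $\{u>2\}$.
\item[(N2)] If $R$ has children $R_-,R_+$, then $R_+$ is not terminal, $R\cap R_\pm=R_\pm^0\subset R^1$, and $\tau_{R_\pm}=\tau_R-1$ near $R^0_\pm$. The iterates of $G$ approach $R_+^0$ uniformly on compact subsets of $R^1-R_-^0$.
\item[(N3)] Apart from this, routes in different clusters are disjoint. Within a cluster the functions $\tau$ agree near the final end.
\item[(N4)] For every $R$ there are neighborhoods $O$ of the union of its cluster and $O'$ of $R$ such that a complete orbit in $O$ either lies in $R$ or meets $O'\cap\{0\le\tau\le1\}$ only at lateral points.
\item[(N5)] $Y$ contains no periodic point and meets no route. Every neighborhood of $Y$ contains all but finitely many routes.
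\item[(N6)] The terminal clusters are indexed by triples $(j,\ell,i)$ with $j,i\ge0$ and $\ell\in\{\ell_0,\ell_1,\dots\}$. Such a cluster has at most $|d|^\ell$ routes. Its final end consists of $\ell2^{j+i}$ periodic points, whose periods are divisible by $\ell$, $2^j$ and $2^i$. Its routes descend from a route $M^{j,\ell}$ that is independent of $i$, and the $M^{j,\ell}$ are distinct.
\end{itemize}
\end{proposition}

The rest of this section proves the proposition.

\subsection{Pieces}

A \emph{piece} is a smooth family $g_t$ of partially defined maps of the plane, viewed as the map $(x,y,t)\mapsto(g_t(x,y),t)$. All families are reparametrized to be constant near their ends, so that they can be concatenated and slightly prolonged.

Let $\cE$ be an alphabet with signs $\varepsilon\colon\cE\to\{\pm1\}$. Choose distinct points $x_a\in[-1/4,1/4]$, $a\in\cE$, and a large $\lambda$. The formula
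\[
\iota(\xi)=x_{\xi_0}+\varepsilon(\xi_0)\lambda^{-1}\iota(\sigma\xi)
\]
defines an embedding $\iota\colon\cE^\N\to\R$. It conjugates $\sigma$ to the map $\phi_\cE(x)=\varepsilon(a)\lambda(x-x_a)$, defined for $|x-x_a|<1/\lambda$. We call $(\phi_\cE(x),\lambda y)$ the \emph{standard repeller} of $\cE$. Only finitely many alphabets and pieces will occur, and one large $\lambda$ serves for all.

More generally, let $\Sigma$ be an SFT and let $\jmath_t\colon\Sigma\to\R^2$ be embeddings such that
\begin{equation}\label{eq:affine}
\jmath_t(\xi)=e_t(\xi)+\lambda^{-1}A_t(\xi)\jmath_t(\sigma\xi).
\end{equation}
Here $e_t\in\R^2$ and $A_t\in O(2)$ depend smoothly on $t$ and on boundedly many letters of $\xi$. Setting $g_t(p)=\lambda A_t(\xi)^{-1}(p-e_t(\xi))$ near $\jmath_t(\xi)$ defines an \emph{expanding piece}, with $g_t\jmath_t=\jmath_t\sigma$. We call $\xi$ the \emph{code} of $\jmath_t(\xi)$. In a piece whose first coordinate is $\phi_\cE(x)$, the code of a point is $\iota^{-1}(x)$.

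For every SFT $\Sigma'\subset\Sigma$, an orbit that stays close enough to $\jmath_t(\Sigma')$ lies in it, uniformly in $t$. Indeed, it gives a pseudo-orbit of $\Sigma'$, which is shadowed by a true orbit. The distance between the two planar orbits stays small and is multiplied by $\lambda$ at each step, so it is zero. The same holds for $\phi_\cE$ and $\iota(\Sigma')$. We refer to this fact as \emph{shadowing}. We use five kinds of pieces.

\medskip\noindent\textbf{Rearrangements.}
Suppose that $e$ and $A$ depend only on $\xi_0$ and that the points $e(a)$ are distinct. Then \eqref{eq:affine} defines an embedding for large $\lambda$. The configuration spaces of the plane and the group $SO(2)$ are connected. So any two such sets of data with the same determinants are joined by an expanding piece. In particular each is joined to a standard repeller with signs $\varepsilon=\det A$.

\medskip\noindent\textbf{Automorphisms.}
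Let $\Psi$ be an automorphism of $\cE^\N$ that preserves the sequence of signs, and let $\iota_+$ be defined like $\iota$ with all signs positive. Interpolate linearly between the successive maps
\[
(\iota,0),\qquad(\iota,\iota_+),\qquad(\iota\Psi,\iota_+),\qquad(\iota\Psi,0).
\]
At all times one coordinate is injective, and \eqref{eq:affine} holds with $A=\diag(\varepsilon,1)$. This expanding piece joins the standard repeller to itself and carries $\iota(\xi)$ to $\iota(\Psi\xi)$.

\medskip\noindent\textbf{Junctions.}
Take finitely many heights $y_i$, far apart, and a smooth function $q$ with $q(y)=(\lambda-1)(y-y_i)$ near $y_i$. Let $\rho\ge0$ vanish exactly on $[1/3,2/3]$ and equal $1$ near $0$ and $1$. Put
\[
g_t(x,y)=(\phi_\cE(x),\,y+\rho(t)q(y)).
\]
At each height $y_i$ there is a standard repeller at $t=0$, an \emph{entrance}, and another at $t=1$, an \emph{exit}. An SFT $\Sigma$ can cross from any entrance to any exit along $\iota(\Sigma)\times\{y=h(t)\}$, where $h$ is smooth and takes the two prescribed heights for $t\le1/3$ and $t\ge2/3$. We fix one $h$ for each pair of heights.

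Near such a crossing let $\varrho$ be $y-h(t)$ multiplied by a function of $t$ that is $1$ near $[1/3,2/3]$ and $0$ near the ends. A nearby complete orbit has $x\in\iota(\Sigma)$ by shadowing. If $\rho(t)>0$, it also has $y=h(t)$. So it lies in the crossing or consists of lateral points.

\medskip\noindent\textbf{The splitting piece.}
Here the letters of $\cE$ carry instructions. By a rearrangement, replace $A(a)$ by $-A(a)$ in the standard repeller for every flip letter $a$. The first coordinate becomes $\phi_{\cE^*}$, where $\cE^*$ is $\cE$ with the signs of the flip letters reversed.

Let $\varsigma$ be an odd diffeomorphism of $\R$ with $\varsigma(y)=2y$ near $0$, $\varsigma(y)>y$ on $(0,1)$, and $\varsigma(y)=1+(y-1)/\lambda$ for $y\ge1/2$. Put $\varsigma_t(y)=(1-t)y/\lambda+t\varsigma(y)$. Keeping the first coordinate, define the image $y'$ of $y$ by
\[
y=t+y'/\lambda\ \text{ at a reset},\qquad y=\varsigma_t(y')\ \text{ at a keep},\qquad y=-\varsigma_t(y')\ \text{ at a flip}.
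\]
For an SFT $\Sigma$, let $K_t(\Sigma)$ be the union of the bounded complete orbits with codes in $\Sigma$. They satisfy $|y|\le2$. So these sets have compact union over $0\le t\le1$, and by shadowing there are no other complete orbits nearby.

Let $t=1$. At a reset $|y-1|\le2/\lambda$, and all inverse branches preserve the condition $||y|-1|\le2/\lambda$. Along a bounded forward orbit without resets, either $|y|=1$ throughout or $y\to0$. Hence the points of $K_1(\Sigma)$ are of two types.
\begin{itemize}
\item The forward orbit satisfies $||y|-1|\le2/\lambda$ throughout, and the signs $s_n$ of $y$ obey \eqref{eq:rule}. These points form an expanding set as in \eqref{eq:affine}, coded by all the pairs $(\xi,s)$ with $\xi\in\Sigma$ that obey \eqref{eq:rule}. The data depend only on $(\xi_0,s_0)$, with $e=(x_{\xi_0},s_0)+O(1/\lambda)$ and $\det A=\varepsilon(\xi_0)$.
\item The forward orbit enters $\{|y|<1/2\}$. From then on there are no resets and $y\to0$ uniformly.
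\end{itemize}
Accordingly the piece has two \emph{outlets}. Beyond $t=1$ we retain the map only near the expanding set, and near the points of $\{y=0\}$ whose codes have no resets. We move these two sets apart by a horizontal translation. The first is then rearranged into a standard repeller. On the second we deform the map $(\phi_{\cE^*}(x),\pm y/2)$ linearly to $(\phi_{\cE^*}(x),0)$.

\medskip\noindent\textbf{Cascades.}
These are products of $\phi_\cE$ with a family of maps of $y$. The family goes linearly from $0$ to $y^2$, and then through $y^2+c$ as $c$ decreases from $0$ to $-6$. Next, its inverse branches $\pm\sqrt{y+6}$ on $[-4,4]$ are deformed linearly to $\pm(2+y/\lambda)$. A final rearrangement leads to a standard repeller of $\cE\times\{\pm\}$, with signs $\pm\varepsilon(a)$.

We recall the standard description of the first period doubling cascade of $y^2+c$; see \cite{CE}, and \cite[Theorem 1.2]{Mi} for the persistence in (Q2). Let $0=c_0>c_1>\cdots$ be its superattracting parameters. For $c\le c_j$ let $\Gamma_j(c)$ be the continuation of the superattracting cycle of period $2^j$.
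\begin{itemize}
\item[(Q1)] For $c_{j+1}\le c\le c_j$ let $Q_j(c)$ be the closure of the unstable set of $\Gamma_j(c)$. It equals $\Gamma_j(c)$ until this cycle doubles. Afterwards it consists of $2^j$ intervals. Their endpoints form an attracting cycle, which attracts $Q_j(c)-\Gamma_j(c)$ and becomes $\Gamma_{j+1}(c_{j+1})$ at $c=c_{j+1}$. There are no other complete orbits near this compact family.
\item[(Q2)] $\Gamma_j(c)$ exists and is repelling for every $c\le c_{j+1}$.
\item[(Q3)] For $c<c_j$, the signs of $y$ along $\Gamma_j(c)$ form a periodic orbit $o_j\subset\{\pm\}^\N$ with $2^j$ points. It is generated by the $j$-th image of the letter $-$ under the substitution $-\mapsto-+$, $+\mapsto--$. Orbits in $Q_j(c)$ have the same signs wherever $y\ne0$. Limits of points of $o_j$ as $j\to\infty$ lie in the period doubling subshift, which has no periodic points.
\end{itemize}
We continue $\Gamma_j$ through the rest of the piece as the cycle with itinerary $o_j$. We shall also use the following consequence.
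\begin{itemize}
\item[(Q4)] No periodic point of the family is a limit of points of $Q_j$ or $\Gamma_j$ as $j\to\infty$.
\end{itemize}
Indeed, if its cycle avoided $0$, its signs would contradict (Q3). If the cycle contained $0$, it would be attracting. Nearby points, for nearby parameters, would then tend to a cycle of the same period, whereas points of $Q_j$ and $\Gamma_j$ tend to cycles of period at least $2^j$.

\subsection{Assembly}

Let $\cE_0\subset\cA$ consist of the $|d|$ letters of $\Sigma_0$, all with sign $\sgn d$. We obtain $\phi$ by extending each branch of $\phi_{\cE_0}$ to a diffeomorphism from a slightly larger interval onto $\R$. Then $\Lambda=\iota(\Sigma_0)$. Let $\cE_1=\cA\times\{\pm\}$, with signs $\pm\sgn d$. Let $\cE_2=\cA\times\{\pm\}^3$, with the sign given by the last track. Take junctions $H_1$ and $H_2$ over $\cE_1$ and $\cE_2$, and connect the following pieces, using each entrance and exit at most once.
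\begin{itemize}
\item The map $(\phi(x),0,u)$ on $\{u\le3\}$ is followed by a cascade, which leads into $H_1$.
\item For each $g\in\cG$ and each junction, the piece of the automorphism $g\times\mathrm{id}$ leads from an exit back to an entrance.
\item An exit of $H_1$ leads to the splitting piece over the letters with blank state. The expanding outlet returns to $H_1$, with $s$ written on the state track.
\item The other outlet is followed by a second cascade, which leads into $H_2$. On entering $H_2$ we record the sign of each letter on the last track.
\item One exit of $H_2$ is left free.
\end{itemize}
The pieces lie in solid cylinders, glued by translations along disjoint discs in their bases. Their union is an orientable thickening of a finite graph. So it embeds in $\R^3$, and we place everything that follows the initial map in $\{u\ge3\}$. This defines $G$. The routes are the following, for $i,j,k\ge0$.
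\begin{itemize}
\item $C_j$ is the family $\iota(\Sigma_0)\times Q_j(c)$ in the first cascade. The root $C_0$ is prolonged backwards along $y=0$ to $u=0$. The children of $C_j$ are $R_-=M_{j,0}$ and $R_+=C_{j+1}$.
\item $M_{j,0}$ follows $\iota(\Sigma_0)\times\Gamma_j$ from $c_{j+1}$ to the end of the cascade, where it has codes $\Sigma_0\times o_j$. It crosses $H_1$ and runs through the splitting piece up to $K_1(\Sigma_0\times o_j)$.
\item $M_{j,k+1}$ starts at the expanding set in $K_1(\Sigma_k\times o_j)$ and reaches $H_1$ with codes $\hat\Sigma_k\times o_j$. It follows the chain from $\hat\Sigma_k$ to $\Sigma_{k+1}$, crossing $H_1$ once for each member of the chain. It then runs through the splitting piece up to $K_1(\Sigma_{k+1}\times o_j)$. The children of $M_{j,k}$ are $R_-=M_{j,k+1}$ and $R_+=C_{j,k,0}$.
\item $C_{j,k,i}$ is the family $\iota(p_k\times o_j)\times Q_i(c)$ in the second cascade. For $i=0$ it is prolonged backwards along $y=0$ to $K_1(\Sigma_k\times o_j)$. Its children are $R_-=T_{j,k,i}$ and $R_+=C_{j,k,i+1}$.
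\item $T_{j,k,i}$ is terminal. It follows $\iota(p_k\times o_j)\times\Gamma_i$ from $c_{i+1}$ to $H_2$, then follows the chain from $p_k$ to $p_{k^*}$, and ends at the free exit.
\end{itemize}
The pieces were defined for all codes over their alphabets, subject only to \eqref{eq:rule} in the expanding outlet. So $G$ is defined near the closure of the union of the routes. Let $U$ be the union of $J\times\R\times(-\infty,2)$ and a small neighborhood of this compact set.

By Lemmas \ref{lem:codes}(i) and \ref{lem:chain}, different passages of a route through the same piece have disjoint sets of codes. So $dt$ has a primitive near each route, which increases along it. We reparametrize this primitive to get $\tau$, keeping $d\tau=dt$ near the ends. The function $\varrho$ has been defined at the junctions, and we put $\varrho=0$ elsewhere.

Property (N1) is clear. Property (N2) follows from (Q1) and the description of $K_1$, since a sequence of $\Sigma_k$ without resets enters $p_k$.

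The final end of $T_{j,k,i}$ has codes $p_{k^*}\times o_j\times o_i$, together with the sign track. That track is the product of $\sgn d$, the two preceding tracks, and a factor $-1$ at the first letter of each block. The chain preserves the stars, so the final end depends only on $(j,\ell_k,i)$. This gives (N6), with $M^{j,\ell_k}=M_{j,k^*}$.

Routes of different clusters that pass through the same piece have disjoint sets of codes, with one exception. In a cascade, routes with the same codes are separated instead by the cycle to which $y$ tends, except at the common ends in (N2). This gives (N3). A complete orbit stays at one value of $t$ in one piece, so (N4) can be checked piece by piece. It follows from shadowing, (Q1), (Q2) and the statements made for junctions and for the splitting piece. For a terminal cluster, apply shadowing to its finite set of codes; a point with such a code that is close to $R$ has a code of $R$.

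Finally, let $Y$ be the set of limits of sequences of points taken from pairwise distinct routes. It is compact and forward invariant, and each of its neighborhoods contains all but finitely many routes. For such a sequence we may assume that all points lie in one piece and that one of the indices $k,j,i$ tends to infinity. If $k\to\infty$, the code of the limit is not periodic, by Lemma \ref{lem:codes}(iii). It also has at most one star, while codes on routes have infinitely many. If $j\to\infty$ or $i\to\infty$, then by (Q3) or (Q4) the corresponding track of the code, or the orbit of $y$ in the corresponding cascade, does not accumulate on any periodic orbit. On a route it always does. This proves (N5) and the proposition. \qed

\section{Proof of Theorem \ref{thm:lyap}}

Take $U$, $G$, $Y$ and the routes from Proposition \ref{prop:tree}. We shall move the saddle of $V_0$ along the tree. The following version of Conley's construction lets us ignore what happens away from the invariant set.

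\begin{lemma}\label{lem:conley}
Let $X\subset U$ be compact, let $\alpha\colon X\to[0,\infty)$ be continuous, and put $I=\Inv\alpha^{-1}(0)$. There is a smooth function $L$ on $\R^3$, as small as we like in the $C^1$ norm, such that $L$ and $dL$ vanish on $I$ and $\alpha+L\circ G-L>0$ on $X-I$.
\end{lemma}

\begin{proof}
Put $X_0=\alpha^{-1}(0)$. Take a finite smooth partition of unity $(\rho_i)$ on a neighborhood of $X\cup G(X)$, with supports of diameter less than $1/n$. Draw an arrow $i\to j$ if some $z\in X_0$ has $z\in\supp\rho_i$ and $G(z)\in\supp\rho_j$. Call $i$ \emph{central} if it lies on a bi-infinite path, and then put $l_i=0$. Let $M$ exceed the number of vertices. If the paths ending at $i$ have finite maximal length $r$, put $l_i=r-M$. In the remaining case the paths starting at $i$ have finite maximal length $r$, and we put $l_i=M-r$. Then $l_j>l_i$ for every arrow $i\to j$, unless both vertices are central.

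The function $L_n=\sum l_i\rho_i$ vanishes near $I$, and
\[
L_n(G(z))-L_n(z)=\sum_{i,j}(l_j-l_i)\rho_i(z)\rho_j(G(z))\ge0
\]
near $X_0$. If $z\in X_0-I$, then for large $n$ no central support contains $z$, since a limit of pseudo-orbits in $X_0$ is a complete orbit. The inequality is then strict at $z$. Take $L=\sum\epsilon_nL_n$, with $\epsilon_n>0$ so small that the series converges in $C^\infty$ and $\epsilon_n(L_n\circ G-L_n)\ge-2^{-n-1}\alpha$ on $X$.
\end{proof}

Below, a prime on $\delta,\mu,\epsilon,\kappa,\psi,W$ or $D$ denotes the object attached to the parent of the route under discussion.

\medskip\noindent\textbf{Step 1: neighborhoods and cut-off functions.}
Number the routes so that parents precede children. By (N5), each route is at positive distance from the union of $Y$ and the routes it does not meet. Choose in order compact neighborhoods $B_R\subset U$, the $n$-th within distance $1/n$ of its route. Write $B_R^+=B_R\cup G(B_R)$, and let $\hat B_R$ be the union of the neighborhoods over the cluster of $R$. We take them so small that:
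\begin{itemize}
\item[(a)] $B_R^+$ misses $Y$, and misses $B_{\tilde R}^+$ if $R\cap\tilde R=\emptyset$. Except for the root, $B_R^+\subset\{u>2\}$.
\item[(b)] $\tau_{R_\pm}=\tau_R-1$ on $B_R^+\cap B_{R_\pm}^+$, and $B_{R_\pm}\cap\{\tau_{R_\pm}\le0\}\subset\Int B_R$.
\item[(c)] On $B_R$ we have $\tau\circ G=\tau$ and $d\tau\ne0$, and $\varrho=0$ unless $\tau$ lies in some compact subinterval of $(0,1)$. Property (N4) holds with $O=\hat B_R$ and $O'=B_R$.
\end{itemize}

All cut-off functions are smooth, with values in $[0,1]$. Let $\chi_1$ be supported in $\Int B_R$ and equal to $1$ on an open set $O_R\supset R$. Put $E_R=\Inv\hat B_R-O_R$. By (c), $\varrho$ has no zero on the compact set $(E_R\cup G(E_R))\cap B_R\cap\{0\le\tau\le1\}$. Let $\chi_2$ be an even function, equal to $1$ near $0$ and nonincreasing on $[0,\infty)$, with nonzero derivative where $0<\chi_2<1$. Take its support so small that $\chi_2(\varrho)$ vanishes near that compact set, and put $\chi_R=\chi_1\cdot\chi_2(\varrho)$.

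Suppose that $z\in\Inv\hat B_R$ and that $z$ or $G(z)$ lies in $\supp\chi_R\cap\{0\le\tau\le1\}$. Then $z\in O_R$, so $z$ belongs to $R$ or is lateral. Hence one of the following holds.
\begin{itemize}
\item[(A)] $\chi_R=\chi_R\circ G=1$ near $z$.
\item[(B)] $z\in O_R$ is lateral. Then $\chi_R\circ G\le\chi_R$ near $z$, and $d\chi_R\wedge d\tau\ne0$ at $z$ if $0<\chi_R(z)<1$.
\end{itemize}

Now let $R$ have children. Take open neighborhoods $O_\pm$ of $R_\pm^0$ on which $\chi_{R_\pm}=\chi_{R_\pm}\circ G=1$, and a cut-off $\vartheta$ supported in $O_+$ and equal to $1$ near $R_+^0$. By (N2) there is $n$ such that $\vartheta\circ G^n=1$ near $R^1-O_-$. Let $\bar\psi$ be a cut-off supported in $\Int B_R$ and equal to $\frac1n\sum_{i=0}^{n-1}\vartheta\circ G^i$ near $R^1$. On a small open neighborhood $Z_R$ of $R^1$ we have $\vartheta\circ G^n=1$ outside $O_-$, and
\begin{equation}\label{eq:psi}
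\bar\psi\circ G-\bar\psi=(\vartheta\circ G^n-\vartheta)/n\ge0,\quad\text{with equality only in }O_-\cup O_+ .
\end{equation}
By \eqref{eq:psi} and (a), a periodic orbit in $Z_R$ lies in $O_-$ or in $O_+$. On it $\bar\psi=0$ or $\bar\psi=1$ respectively, and therefore $d\bar\psi=0$.

By (c), $B_R\cap\Inv\hat B_R\cap\{\tau=1\}=R^1$. Compactness therefore gives, for every route, a number $0<\delta_R<1/8$ with these properties.
\begin{itemize}
\item[(d)] The alternative (A) or (B) remains valid with $0\le\tau\le1+2\delta_R$ in place of $0\le\tau\le1$. The points of $B_R\cap\Inv\hat B_R$ with $|\tau-1|\le2\delta_R$ satisfy (A).
\item[(e)] If $R$ has children, those points lie in $Z_R$. Moreover $B_{R_\pm}\cap\{\tau_{R_\pm}\le2\delta_R\}$ lies in $\Int B_R$, and $\varrho_{R_\pm}$ vanishes on it.
\end{itemize}
For a route with children put $\psi_R=\kappa_R(\tau-1)\bar\psi$, where $\kappa_R$ is a cut-off equal to $1$ on $[-\delta_R,\delta_R]$ and supported in $(-2\delta_R,2\delta_R)$. For the root we put $\psi'=0$. We also take $\delta'>0$ so small that (A) holds on $\Lambda\times\{0\}\times[-2\delta',2\delta']$, that $\tau=u$ near this set, and that $V_0=V^{\rm in}$ for $r\le3\delta'$.

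\medskip\noindent\textbf{Step 2: the function $\beta$.}
Put $N_R=B_R\cap\{0\le\tau\le1+\delta_R\}$. The set $N=Y\cup\bigcup N_R$ is a compact subset of $U$. Let $\beta$ be the quotient of two smooth nonnegative functions on $\R^3$, whose zero sets are $N\cup\{u\le1\}$ and $\partial U\cap\{u\ge2\}$. Then (ii) holds. Take the cube $B$ large enough for (i) and so that it contains every $B_R^+$. Define the compact sets
\[
X=\{z\in U\cap2B: G(z)\in2B,\ \beta(z)\le1\},\qquad I=\Inv(X\cap\beta^{-1}(0)).
\]
In $\{u<2\}$, the set $I$ lies in $\Lambda\times\{0\}\times\R$. We claim that
\begin{equation}\label{eq:stay}
\text{a complete orbit in $I$ that meets $B_R\cap\{\delta'<\tau\le1+2\delta_R\}$ lies in $\hat B_R$.}
\end{equation}
This is clear in $\{u<2\}$. Elsewhere, remove from each $N_R$ the part that lies in the corresponding set of its parent. By (b) and (e), what remains is $N_R\cap\{\tau>\delta'\}$. Group these remainders by clusters. By (a), (b) and the invariance of $\tau$, the map $G$ sends no point from one group to another, or to $Y$. So the orbit stays in one group, which is that of $R$ or that of a child. In the second case the orbit meets $B_{R_\pm}\cap\{\tau_{R_\pm}\le2\delta_R\}\subset B_R$. It cannot leave this set in either direction of time, because by (a) the other routes $\tilde R$ in the cluster of the child have $B^+_{\tilde R}\cap B_R^+=\emptyset$. This proves \eqref{eq:stay}.

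For a function $P$ of $(z,v)$ write $\Delta P=P\circ F_0-P$ on $X\times\R$. Apply Lemma \ref{lem:conley} with $\alpha=\beta/2$. Then $D_0=\beta/2+\Delta L$ is nonnegative on $X$ and vanishes exactly on $I$. We shall repeatedly use the following consequence of compactness.
\begin{itemize}
\item[($*$)] Let $D\ge0$ be continuous on $X$ and let $O$ be a neighborhood of its zero set. If $\Delta P\ge0$ over $O$, and $\sup|P|$ is small enough in terms of $D$ and $O$, then $\Delta P\ge-D$.
\end{itemize}
Fix positive weights with sum $1$: a weight $a_0$, a weight $a_R$ for each route with children, and a weight $a_T$ for each final end $T$ of a terminal cluster.

By \eqref{eq:stay}, (e) and \eqref{eq:psi}, we have $\Delta\psi_R\ge0$ near $I$. So for every small $\epsilon_R>0$,
\[
D_R:=a_RD_0+\epsilon_R\Delta\psi_R\ \ge\ \tfrac12a_RD_0 .
\]
In particular $D_R$ vanishes only at points of $I$ where $\Delta\psi_R=0$. For the root put $D'=a_0D_0$.

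\medskip\noindent\textbf{Step 3: moving the saddle.}
We construct inductively a level $\mu_R$ and a continuous function $W_R\le0$ on the $(\tau,v)$-plane. On the half-plane $\tau\ge1-2\delta_R$ they will satisfy:
\begin{itemize}
\item[(W)] The support of $W_R$ is compact, lies in $\{\tau\le1+\delta_R/2\}$ and meets the line $v=\mu_R$ only at $(1,\mu_R)$. The function $v+W_R$ is regular except at that point.
\end{itemize}
For the root put $W_R^0=V^{\rm in}(\tau,v)-v$ and $\mu'=0$. For any other route put $W_R^0(\tau,v)=W'(\tau+1,v)$. In both cases $W_R^0=0$ for $\tau\ge\delta'/2$. Define
\[
w_R=v+\epsilon'\kappa'(\tau)\ \text{ if $R$ is a child of type $R_+$},\qquad w_R=v\ \text{ otherwise},
\]
and put $\mu_R=w_R(0,\mu')$. If $\epsilon'$ is small, then $w_R+W_R^0$ is regular on $\{\tau\ge-2\delta'\}$ except at $(0,\mu')$. Indeed, $\kappa'$ is constant on $[-\delta',\delta']$, we have $\partial_v(w_R+W_R^0)=1$ for $\tau\ge\delta'$, and (W) gives a positive lower bound for the gradient of $v+W_R^0$ on $\{-2\delta'\le\tau\le-\delta'\}$.

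In the coordinates $(\tau,w_R)$ consider the rectangle
\[
\mathcal R=\{-\delta'\le\tau\le1+\delta_R/2,\ |w_R-\mu_R|\le\eta_R\}.
\]
Its middle line contains the points $(\tau,v)=(0,\mu')$ and $(1,\mu_R)$, and it meets $\supp W_R^0$ only at the first. Thus $\sup_{\mathcal R}|W_R^0|\to0$ as $\eta_R\to0$. Let $H_R$ be a diffeomorphism supported in $\Int\mathcal R$ that preserves $w_R$ and sends $(1,\mu_R)$ to $(0,\mu')$. Put
\[
W_R=W_R^0\circ H_R,\qquad P_R(z,v)=\chi_R(z)\,(W_R-W_R^0)(\tau(z),v).
\]
Since $w_R+W_R=(w_R+W_R^0)\circ H_R$,
\begin{equation}\label{eq:regular}
w_R+W_R\text{ is regular on }\{\tau\ge-2\delta'\}\text{ except at }(1,\mu_R).
\end{equation}
As $w_R=v$ for $\tau\ge2\delta'$, property (W) follows. Moreover $\sup|P_R|\to0$ as $\eta_R\to0$.

We check that $\Delta P_R\ge0$ over a neighborhood of the zero set of $D'$ that does not depend on $\eta_R$. Let $z\in I$ and $\Delta\psi'(z)=0$. We may assume that $z$ or $G(z)$ lies in $\supp\chi_R\cap\{-\delta'\le\tau\le1+\delta_R/2\}$, since otherwise $\Delta P_R=0$ near $z$.
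\begin{itemize}
\item If $\tau\le\delta'$ at that point, apply (e), \eqref{eq:stay} and \eqref{eq:psi} to the parent. They give $z\in O_-\cup O_+$. By (a), $z$ lies in the set that belongs to $R$, so (A) holds. For the root, (A) holds by the choice of $\delta'$.
\item If $\tau>\delta'$, then (A) or (B) holds, by \eqref{eq:stay} and (d).
\end{itemize}
In both cases $\beta=0$ near $z$, so $F_0$ preserves $\tau$ and $v$ there. Under (A) we get $\Delta P_R=0$. Under (B) we get $\Delta P_R=(\chi_R\circ G-\chi_R)W_R\ge0$, because both factors are nonpositive. By ($*$), for small $\eta_R$,
\begin{equation}\label{eq:budget}
\Delta P_R\ge-D'/2 .
\end{equation}

For each route we choose, in this order, an open interval $J_R\ni\mu_R$, the number $\eta_R$ and, if there are children, the number $\epsilon_R$. Each can be arbitrarily small. The children have the distinct levels $\mu_R$ and $\mu_R+\epsilon_R$. So we can require that $[\mu_R-\eta_R,\mu_R+\eta_R]\subset J_R\subset(-1/8,1/8)$, and that $J_{R_-}$ and $J_{R_+}$ be disjoint subintervals of $J_R$. Distinct terminal routes then have disjoint intervals. We also require that $\tilde L=L+\sum\epsilon_R\psi_R$ converge in $C^\infty$ and be $C^1$-small, and that $\sum\sup|P_R|$ be small. The sums are locally finite off $Y$. Put $V_1=V_0+\tilde L+\sum P_R$.

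\begin{lemma}\label{lem:singular}
Let $z\in I$ be periodic and $|v|\le1/2$. Then $V_1$ is regular at $(z,v)$, unless $z\in R^1$ and $v=\mu_R$ for some terminal route $R$.
\end{lemma}

\begin{proof}
We have $z\notin Y$ and $dL(z)=0$. If $u<2$, then near $z$ the function $V_1-L$ equals $V^{\rm in}\circ H_R$ over the rectangle of the root, and $V_0$ elsewhere. So it is regular. From now on $u\ge2$, and thus $V_0=v$.

Suppose that $z\in B_R$ and $|\tau_R(z)-1|\le2\delta_R$ for a route $R$ with children. By \eqref{eq:stay} and (e), the orbit of $z$ lies in $Z_R$, and hence in one of the sets $O_\pm$. Near $z$ we have $\chi_R=\chi_{R_\pm}=1$, so $P_R+P_{R_\pm}=W_{R_\pm}(\tau_R-1,v)$. Recall the values of $\bar\psi$ and $d\bar\psi$ at $z$. They show that $V_1$ differs from $(w_{R_\pm}+W_{R_\pm})(\tau_R-1,v)$ by a smooth function whose differential vanishes at $z$. So $V_1$ is regular by \eqref{eq:regular}.

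Otherwise all $\psi_R$ vanish near $z$. The routes whose terms $P_R$ have support over $z$ then satisfy $\tau_R(z)>2\delta'$ and belong to one cluster. Their intervals $J_R$ are disjoint, so at most one term is present near $(z,v)$. If there is none, we are done. If there is one, then $V_1=L+v+\chi_RW_R$ there, and (A) or (B) holds.

Under (A), \eqref{eq:regular} gives regularity unless $(\tau,v)=(1,\mu_R)$. In that case $z\in R^1$, and $R$ is terminal because the preceding case has been excluded. Under (B), $W_R$ is smooth near the point. If it vanishes there, so does $dW_R$, because $W_R\le0$; then $dV_1=dv$. If $\chi_R(z)$ is $0$ or $1$, then $d\chi_R=0$ and $dV_1$ equals $dv$ or $d(v+W_R)$. In the remaining case the term $W_R\,d\chi_R$ is independent of $d\tau$ and $dv$. So $dV_1\ne0$.
\end{proof}

\noindent\textbf{Step 4: fusing the saddles of a cluster.}
Let $T$ be the final end of a cluster $(j,\ell,i)$ with $i\le|d|^\ell$. Take a cut-off $\chi_T$ equal to $1$ near $T$. Its support should miss the neighborhoods of all nonterminal routes, and lie in an open set where $\beta=0$, all the $\chi_R$ of the cluster equal $1$ and their functions $\tau$ agree. By (c), \eqref{eq:stay} and compactness there is $0<\delta_T<1/8$ with this property: if $z\in I$ and $z$ or $G(z)$ lies in $\supp\chi_T\cap\{|\tau-1|\le\delta_T\}$, then $\chi_T=\chi_T\circ G=1$ near $z$. Let $k_T$ be a cut-off on $\R^2$, equal to $1$ near the origin and supported in the disc of radius $\delta_T$. These choices do not depend on Step 3.

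Over $\supp\chi_T$, for $|v|\le1/2$, we have $V_1=L+\Theta(\tau,v)$, where $\Theta=v+\sum W_R$ and the sum runs over the cluster. Let $[\mu-e,\mu+e]$ be the closure of the interval attached to the common ancestor $M^{j,\ell}$. It contains all the levels $\mu_R$ of the cluster. Define $H(1,\mu)=(1,\mu)$ and, elsewhere,
\[
H(\tau,v)=\left(\tau,\ v+e\,k_T(\tau-1,v-\mu)\,\frac{v-\mu}{\sqrt{(\tau-1)^2+(v-\mu)^2}}\right).
\]
If $e$ is small, the second component has positive derivative in $v$ off $(1,\mu)$. So $H$ is a local diffeomorphism there, with values outside $\{1\}\times[\mu-e,\mu+e]$. Hence $\Theta\circ H$ is regular except at $(1,\mu)$, where it is discontinuous. Put
\[
P_T=\chi_T\cdot(\Theta\circ H-\Theta).
\]
Then $\Delta P_T=0$ over a fixed neighborhood of $I$, and $|P_T|\le e+2\sum\sup|P_R|$, summed over the cluster. By ($*$), we have $\Delta P_T\ge-a_TD_0$ once $e$ and these $P_R$ are smaller than a bound that is known before Step 3.

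We impose these bounds during Step 3. This is possible because each $M^{j,\ell}$ serves only the finitely many clusters with $i\le|d|^\ell$, and each terminal route belongs to one cluster. We make $\sum\sup|P_T|$ small in the same way. After $P_T$ is added, the exceptional points of Lemma \ref{lem:singular} over $T$ are replaced by the single set $T\times\{\mu\}$.

\medskip\noindent\textbf{Step 5: conclusion.}
Let $P=\sum P_R+\sum P_T$. It is supported in $\{u\ge-1/2,\ |v|\le1/4\}$. Summing the inequalities $D_R\ge0$, \eqref{eq:budget} and $\Delta P_T\ge-a_TD_0$, we get on $X\times\R$
\begin{equation}\label{eq:total}
\beta/2+\Delta\tilde L\ge0,\qquad \beta/2+\Delta\tilde L+\Delta P\ge0 .
\end{equation}
Let $\kappa(u,v)=\kappa_1(u)\kappa_2(v)$ be a cut-off equal to $1$ on $\{u\ge-1,\ |v|\le1/2\}$ and to $0$ where $u\le-2$ or $|v|\ge1$. Define
\[
V=V_0+\kappa\tilde L+P .
\]
We may assume that $|\tilde L|+|P|<1/8$, that $\sup|\tilde L|\cdot\sup|\partial_v\kappa|\le1/2$, and that $V_0+\kappa\tilde L$ is regular wherever $(u,v)\ne(0,0)$.

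We verify (iii). Let $(z,v)$ be as in that statement. Then $V_0\circ F_0-V_0=\beta$. Indeed, $F_0$ fixes $(u,v)$ if $u\le1$, and otherwise $V_0=v$ at both points. If $\beta(z)\ge1/4$, this already gives $V\circ F_0\ge V$. So let $\beta(z)<1/4$, whence $z\in X$. If the point or its image lies in the support of $P$, then $\kappa=1$ at both, and the second inequality in \eqref{eq:total} applies. If neither does, then $\Delta V\ge\beta/2+\kappa\,\Delta\tilde L\ge0$ by the first.

We verify (iv). Let $(z,v)\in S$ be fixed by $F_0^n$. Then $(z,v)$ lies in $\{u\ge-1/2,\ |v|\le1/4\}$, so $\kappa=1$ near it. Also $\beta$ vanishes along its orbit, so $z\in I$. By Lemma \ref{lem:singular} and Step 4, $z$ belongs to the final end of a cluster $(j,\ell,i)$. By (N6), each of $\ell$, $2^j$ and $2^i$ divides $n$. There is one possible value of $v$ if $i\le|d|^\ell$, and there are at most $|d|^\ell<i\le n$ otherwise. Write $n=2^\nu n'$ with $n'$ odd. The number of points $(z,v)$ is at most
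\[
n\Big(\sum_{\ell\mid n}\ell\Big)\Big(\sum_{j\le\nu}2^j\Big)^2\le n\cdot2^{\nu+1}(n')^2\cdot4^{\nu+1}\le8n^4 .
\]
This proves Theorem \ref{thm:lyap}. \qed

\end{document}
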